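\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{\textbf{Remark}}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\ra}{\rightarrow}
\newcommand{\we}{\wedge}
\newcommand{\id}{\mathbf{1}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cy}{\mathcal{Y}}
\newcommand{\cz}{\mathcal{Z}}
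\newcommand{\HOM}{\mathcal{H}om}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tria}{Tria}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Parametrizing recollement data without flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
P.~Nicol\'as and M.~Saor\'in proved that every recollement of the derived category of a $k$-flat dg category $\ca$ is induced by a homological epimorphism starting in $\ca$. We find the optimal replacement for flatness: the tensor products of the complexes of morphisms of $\ca$ should agree with the derived ones. For arbitrary $\ca$, we characterize the recollements which are induced by a homological epimorphism on every one-point extension of $\ca$. The statement with no hypothesis on $\ca$ holds precisely when $k$ is von Neumann regular; it fails for a finite ring and for a ring of global dimension $2$. Finally, we show that their weak version of the \emph{generalized smashing conjecture} cannot be upgraded to the full conjecture even for finite dimensional algebras. Over any field, the conjecture fails for the derived category of an algebra of dimension $19$ and for the stable category of a symmetric algebra of dimension $76$. The second example disproves the telescope conjecture for module categories of H.~Krause and \O.~Solberg.
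\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

Let $\ca$ be a small dg category over a commutative ring $k$. A dg functor $F:\ca\ra\cb$ is a \emph{homological epimorphism} if the restriction $F_*:\cd\cb\ra\cd\ca$ is fully faithful. The essential image of $F_*$ is then the middle class of a TTF triple on $\cd\ca$, and so $F$ determines a recollement. The main theorem of P.~Nicol\'as and M.~Saor\'in \cite[Theorems 4 and 5]{NS} says that, if $\ca$ is $k$-flat, all the TTF triples arise in this way.

The following is known in the absence of flatness.
\begin{enumerate}[1)]
\item One may replace $\ca$ by a cofibrant model \cite[Lemma 5]{NS}. Accordingly, S.~Bazzoni and J.~\v{S}\v{t}ov\'i\v{c}ek \cite[Proposition 2.5]{BS} obtain every TTF triple on the derived category of a dg algebra $A$ from a zigzag $A\overset{\sim}{\leftarrow}A'\ra B$.
\item For rings of weak global dimension at most $1$, genuine homological epimorphisms of rings suffice \cite[section 3]{BS}.
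\item The model categories of dg algebras and of dg categories are in general not left proper, because freely adjoining a morphism creates underived tensor products. Their $k$-flat objects are left proper. See the work of C.~Braun, J.~Chuang and A.~Lazarev \cite{BCL}, J.~Holstein \cite{Holstein} and W.-K.~Yeung \cite{Yeung}.
\end{enumerate}
The results in 3) show that the obvious way of straightening the zigzag in 1) can go wrong. They leave open whether some other dg functor starting in $\ca$ does the job. Our first aim is to settle this question and to find the exact hypothesis under which the theorem holds.

The same paper proves that every smashing subcategory of a compactly generated triangulated category is generated by Milnor colimits of compact objects. By B.~Keller's example \cite{KellerSmash}, the compact objects themselves do not always suffice. Our second aim is to show that they do not suffice even for finite dimensional algebras.

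\subsection{Contents}

Section \ref{prelim} fixes the notation. There we call a class of complexes of $k$-modules \emph{Tor-independent} if all the finite tensor products of its members agree with the derived ones.

In section \ref{homepi} the dg category $\ca$ is arbitrary and we work with one TTF triple $(\cx,\cy,\cz)$ at a time. We construct a homological epimorphism whenever tensoring with certain complexes keeps the $\ch$-projective objects of $\cx$ inside $\cx$ (Theorem \ref{construction}). We then prove that this property, required of all complexes, is \emph{equivalent} to the existence of homological epimorphisms on all the one-point extensions of $\ca$ (Theorem \ref{onepoint}).

Section \ref{param} contains the main result, Theorem \ref{optimal}. It says that the conclusion of \cite[Theorem 4]{NS} holds for all the dg categories whose complexes of morphisms are tensor products of members of a class $\cn$ \emph{if and only if} $\cn$ is Tor-independent. When $\cn$ consists of modules, the necessity is already visible on categories whose modules of morphisms are $0$, $k$ or members of $\cn$. It follows that the conclusion holds for all dg categories over $k$ if and only if $k$ is von Neumann regular (Corollary \ref{base}). Moreover, the bound on the dimension in 2) is sharp (subsection \ref{examples}).

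In section \ref{smash} we disprove the generalized smashing conjecture for derived categories of finite dimensional algebras and for stable categories of symmetric algebras (Theorem \ref{counter}). This also disproves the telescope conjecture for module categories (Corollary \ref{counter}).

\section{Notation and preliminary results}\label{prelim}

A statement is quoted by the number of the subsection containing it. Throughout, $k$ is a commutative ring and $\otimes$ means $\otimes_k$. Dg categories are small, and dg categories and dg functors are $k$-linear.

\subsection{Dg modules}\label{modules}

As in \cite{Keller, NS}, we write $\cc_{dg}\ca$ for the dg category of right dg $\ca$-modules, $\ch\ca$ for its homotopy category and $\cd\ca$ for the derived category. We put $A^\we:=\ca(?,A)$ and denote by $\HOM_\ca(M,M')$ the complex of morphisms between two modules. The smallest full triangulated subcategory containing a class $\cp$ and closed under coproducts is $\Tria(\cp)$. The $\ch$-projective modules form the subcategory $\Tria(\{A^\we\}_{A\in\ca})$ of $\ch\ca$ \cite[section 3]{Keller}.

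For a complex $N$ of $k$-modules and a dg $\ca$-module $M$, the module $N\otimes M$ is given by $A\mapsto N\otimes M(A)$. This tensor product is \emph{not} derived. It satisfies
\begin{equation}\label{adj}
\HOM_\ca(N\otimes M,M')\cong\HOM_k(N,\HOM_\ca(M,M')).
\end{equation}
Let $\bp N\ra N$ be an $\ch$-projective resolution over $k$. Since $\bp N$ lies in the subcategory $\Tria(k)$ of $\ch k$, we have
\begin{equation}\label{pN}
\bp N\otimes M\in\Tria(M)\quad\text{in }\cd\ca.
\end{equation}

\subsection{TTF triples}\label{ttf}

Let $\cd$ be a compactly generated triangulated category and $\cd^c$ its subcategory of compact objects. A \emph{TTF triple} is a triple $(\cx,\cy,\cz)$ such that $(\cx,\cy)$ and $(\cy,\cz)$ are t-structures. The three classes are triangulated subcategories, and $\cx$ and $\cy$ are closed under coproducts. We write $\tau_\cx$ for the right adjoint of $\cx\hookrightarrow\cd$ and $\tau^\cy$ for the left adjoint of $\cy\hookrightarrow\cd$. A \emph{$\cy$-reflection} is a morphism $M\ra Y$ with $Y\in\cy$ and with cone in $\cx$; in that case $Y\cong\tau^\cy M$. We will use the following results of \cite{NS}.
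\begin{enumerate}[(a)]
\item TTF triples are in bijection with equivalence classes of recollements. They are also in bijection with \emph{smashing} subcategories, that is, triangulated aisles $\cx$ such that $\cx^\bot$ is closed under coproducts (subsections 2.1 and 2.4).
\item For a set $\cp$ of compact objects, $\Tria(\cp)$ is smashing. We call the corresponding triple \emph{compactly generated}. For every TTF triple, $\cy$ is a compactly generated category and $\tau^\cy$ takes $\cd^c$ to $\cy^c$ (Lemmas 2.2 and 2.3).
\item Let $\ci$ be an idempotent two-sided ideal of $\cd^c$ with $\ci[1]=\ci$. Then the objects $Y$ such that $\cd(f,Y)=0$ for all $f\in\ci$ form the middle class of a TTF triple (Theorem 6.2).
\item Every smashing subcategory is $\Tria(\cp)$ for a set $\cp$ of Milnor colimits of compact objects (Corollary 6.4.2).
\end{enumerate}

\subsection{Recognizing homological epimorphisms}\label{recognition}

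For a dg functor $F:\ca\ra\cb$, we denote by $F^*$ the extension of scalars, which is left adjoint to $F_*$ on dg modules. We say that $F$ \emph{induces} a TTF triple $(\cx,\cy,\cz)$ on $\cd\ca$ if $F_*:\cd\cb\ra\cd\ca$ is fully faithful with essential image $\cy$.

\begin{lemma}
If $F$ induces $(\cx,\cy,\cz)$, then the canonical morphism $A^\we\ra F_*(FA)^\we$ is a $\cy$-reflection for every $A\in\ca$. The converse holds if $F$ is surjective on objects.
\end{lemma}
\begin{proof}
These morphisms are the values at the modules $A^\we$ of the unit $\eta$ of the adjunction $(\mathbf{L}F^*,F_*)$. This proves the first assertion.

For the converse, note that $F_*$, $\mathbf{L}F^*$ and $\tau^\cy$ preserve coproducts. By infinite d\'evissage, $F_*$ takes values in $\cy$ and $\tau^\cy(\eta_M)$ is invertible for every $M\in\cd\ca$. Hence $\eta_M$ is invertible for $M\in\cy$, and the essential image of $F_*$ is $\cy$. By the triangle identity, $F_*$ takes the counit to an isomorphism. As $F$ is surjective on objects, $F_*$ reflects isomorphisms. So the counit is invertible.
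\end{proof}

\begin{remark}
Suppose that $\ca$ has finitely many objects, and let $\Lambda=\bigoplus_{A,A'}\ca(A,A')$ be its dg algebra, so that $\cd\Lambda\simeq\cd\ca$. If a triple is induced by a dg functor $F:\Lambda\ra\cb$, then it is also induced by a dg functor starting in $\ca$. Indeed, let $B$ be the endomorphism dg algebra of the object in the image of $F$, and put $\cb'(A,A'):=F(\id_{A'})\,B\,F(\id_A)$. A direct summand of a reflection is a reflection, so the lemma applies to $\ca\ra\cb'$.
\end{remark}

\subsection{Tor-independence}\label{torind}

Let $\cn$ be a class of complexes of $k$-modules. A \emph{word} in $\cn$ is a complex isomorphic to $N_1\otimes\dots\otimes N_n$ with $n\geq0$ and $N_i\in\cn$. The empty word is $k$.

\begin{definition}
The class $\cn$ is \emph{Tor-independent} if the canonical morphism
\[N_1\Lt\dots\Lt N_n\ra N_1\otimes\dots\otimes N_n\]
is invertible in $\cd k$ for all $n$ and all $N_1,\dots,N_n\in\cn$, repetitions being allowed. A dg category is \emph{Tor-independent} if its complexes of morphisms form such a class.
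\end{definition}

By induction on $n$, it is equivalent to ask that $\bp W\otimes W'\ra W\otimes W'$ be a quasi-isomorphism for all words $W$ and $W'$. In particular, $k$-flat dg categories are Tor-independent.

\section{Homological epimorphisms of arbitrary dg categories}\label{homepi}

In this section $\ca$ is any dg category and $(\cx,\cy,\cz)$ is a TTF triple on $\cd\ca$.

\subsection{The construction}\label{construction}

We say that the triple is \emph{stable under} a complex $N$ of $k$-modules if $N\otimes P\in\cx$ for every $\ch$-projective module $P\in\cx$.

\begin{theorem}
Assume that $(\cx,\cy,\cz)$ is stable under all the words in the complexes of morphisms of $\ca$. Then it is induced by a homological epimorphism $F:\ca\ra\cb$ which is the identity on objects.
\end{theorem}

As in \cite{NS} and \cite{Dwyer}, we obtain $\cb$ from endomorphisms of local objects. In \cite{NS}, flatness ensures that $\ch$-injective bimodules are $\ch$-injective on one side. We replace this step by a small object argument in the homotopy category.

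\begin{proof}
Write $\cx=\Tria(\cp)$ for a set $\cp$ of $\ch$-projective modules. Let $\cs$ be the set of modules $W\otimes P[n]$, where $P\in\cp$, $n\in\Z$ and $W$ is a finite, possibly empty, tensor product of complexes of morphisms of $\ca$. By hypothesis $\cs\subseteq\cx$. Up to isomorphism, $\cs$ is closed under shifts and under the functors $\ca(A,A')\otimes{?}$. Call a module $E$ \emph{$\cs$-local} if $\HOM_\ca(S,E)$ is acyclic for every $S\in\cs$.

\emph{First step: a dg functor $G:\ca\ra\cc_{dg}\ca$ with $\cs$-local values.} Cones and colimits of dg functors $\ca\ra\cc_{dg}\ca$ are computed objectwise. Let $\lambda$ be an infinite regular cardinal larger than the number of elements of each $S\in\cs$. We define a chain $G_\alpha$, $\alpha\leq\lambda$, of such functors. It starts with the Yoneda functor $G_0(A)=A^\we$, and we take unions at limit ordinals.

Suppose that $G_\alpha$ is defined. A morphism of dg modules $u:S\ra G_\alpha(A)$ yields a morphism of dg functors
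\[\ca(A,?)\otimes S\ra G_\alpha,\qquad f\otimes s\mapsto G_\alpha(f)(u(s)).\]
We define $G_{\alpha+1}$ as the cone of
\[\bigoplus_{(A,S,u)}\ca(A,?)\otimes S\ra G_\alpha,\]
where the sum runs over all $A\in\ca$, all $S\in\cs$ and all such $u$. By construction, each $u$ becomes null-homotopic in $G_{\alpha+1}(A)$.

Put $G:=G_\lambda$ and let $\eta_A:A^\we\ra G(A)$ be the inclusion. By the choice of $\lambda$, any morphism $S\ra G(A)$ with $S\in\cs$ factors through some $G_\alpha(A)$ with $\alpha<\lambda$, and so it is null-homotopic. Since $\cs$ is closed under shifts, $G(A)$ is $\cs$-local.

\emph{Second step: if $C:=G(A)/A^\we$ and $E$ is $\cs$-local, then $\HOM_\ca(C,E)$ is acyclic.} This is the argument of Eklof's lemma \cite{GT}. The modules $C_\alpha:=G_\alpha(A)/A^\we$ form a continuous chain with $C_0=0$. Each inclusion $C_\alpha\subseteq C_{\alpha+1}$ splits as a morphism of graded modules. Its cokernel is a coproduct of modules $\ca(A',A)\otimes S[1]$, and these are isomorphic to members of $\cs$. Thus $\HOM_\ca(C_{\alpha+1}/C_\alpha,E)$ is acyclic.

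Given a cycle $f$ of $\HOM_\ca(C,E)$, we construct compatible graded morphisms $h_\alpha:C_\alpha\ra E$ with $dh_\alpha=f|_{C_\alpha}$. At a limit ordinal we take the union. At a successor, we extend $h_\alpha$ to a graded morphism $h'$ on $C_{\alpha+1}$. The cycle $f-dh'$ vanishes on $C_\alpha$. Hence it equals $dh''$ for some $h''$ factoring through $C_{\alpha+1}/C_\alpha$, and we put $h_{\alpha+1}:=h'+h''$. In the end $f=dh_\lambda$.

\emph{Third step: $\eta_A$ is a $\cy$-reflection.} The modules of $\cp$ are $\ch$-projective and belong to $\cs$, so the first step gives $G(A)\in\cy$. Let $E\in\cy$ be $\ch$-injective. Since $\cs\subseteq\cx$, the module $E$ is $\cs$-local. The second step then gives $(\cd\ca)(C,E)=0$. Hence $C\in{}^\bot\cy=\cx$.

\emph{Fourth step: the dg category $\cb$.} Let $\cb$ have the same objects as $\ca$, with
\[\cb(A,A'):=\HOM_\ca(G(A),G(A')).\]
Let $F:\ca\ra\cb$ act on morphisms as $G$ does. Since $\eta_A$ splits as a morphism of graded modules, composition with $\eta_A$ is a surjection
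\[\cb(A,A')\ra\HOM_\ca(A^\we,G(A'))=G(A')(A).\]
Its kernel $\HOM_\ca(G(A)/A^\we,G(A'))$ is acyclic by the first two steps. By naturality of $\eta$, these surjections form a quasi-isomorphism of dg $\ca$-modules $F_*(FA')^\we\ra G(A')$. Its composition with $A'^\we\ra F_*(FA')^\we$ is $\eta_{A'}$. By the third step, Lemma \ref{recognition} applies.
\end{proof}

\subsection{An obstruction}\label{obstruction}

\begin{lemma}
Suppose that $F:\ca\ra\cb$ induces $(\cx,\cy,\cz)$, and let $P\in\cx$ be $\ch$-projective. Then $F^*P$ is contractible. Moreover, for every complex $N$ and every dg $\cb$-module $E$, each morphism of dg modules $N\otimes P\ra F_*E$ is null-homotopic.
\end{lemma}
\begin{proof}
Since $F_*F^*P\in\cy$, we have
\[(\ch\cb)(F^*P,F^*P)\cong(\ch\ca)(P,F_*F^*P)\cong(\cd\ca)(P,F_*F^*P)=0.\]
So $F^*P$ is contractible. Therefore $\HOM_\ca(P,F_*E)\cong\HOM_\cb(F^*P,E)$ is a \emph{contractible} complex of $k$-modules. By \eqref{adj}, so is $\HOM_\ca(N\otimes P,F_*E)$.
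\end{proof}

\subsection{One-point extensions}\label{onepoint}

Let $M$ be a dg $\ca$-module. The \emph{one-point extension} $\ca[M]$ is obtained by adding to $\ca$ an object $\omega$ with
\[\ca[M](A,\omega)=M(A),\qquad\ca[M](\omega,\omega)=k,\qquad\ca[M](\omega,A)=0.\]
Let $\rho$ be the restriction of modules from $\ca[M]$ to $\ca$. Its left adjoint $\iota$ is the extension by zero. We have $\rho\iota=\id$ and $\rho(\omega^\we)=M$. Both functors preserve coproducts and acyclic modules, and $\iota$ preserves $\ch$-projective modules.

The pair $(\iota\cx,\rho^{-1}\cy)$ is a t-structure on $\cd(\ca[M])$. Indeed, the two classes are orthogonal by adjunction, and for any module $E$ the cone of $\iota\tau_\cx\rho E\ra\iota\rho E\ra E$ restricts to $\tau^\cy\rho E$. Since $\rho^{-1}\cy$ is closed under coproducts, we obtain a TTF triple, which we call the \emph{extended triple}. Note that $\rho$ takes $\rho^{-1}\cy$-reflections to $\cy$-reflections.

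\begin{proposition}
Let $N$ be a complex, let $P\in\cx$ be $\ch$-projective and put $M:=N\otimes P$. If the extended triple on $\cd(\ca[M])$ is induced by a homological epimorphism starting in $\ca[M]$, then $M\in\cx$.
\end{proposition}
\begin{proof}
Let $F$ be such a homological epimorphism. The morphism of dg modules $u:\omega^\we\ra F_*(F\omega)^\we$ is a reflection by Lemma \ref{recognition}. So $\rho u$ is a $\cy$-reflection of $M$. By adjunction, $\rho u$ corresponds to a morphism
\[N\otimes\iota P=\iota M\ra F_*(F\omega)^\we,\]
which is null-homotopic by Lemma \ref{obstruction}. Thus the reflection $M\ra\tau^\cy M$ is the zero morphism. By its universal property, the identity of $\tau^\cy M$ is zero. Hence $M\in\cx$.
\end{proof}

\begin{theorem}
The following assertions are equivalent:
\begin{enumerate}[1)]
\item The triple $(\cx,\cy,\cz)$ is stable under every complex of $k$-modules.
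\item For every dg $\ca$-module $M$, the extended triple is induced by a homological epimorphism starting in $\ca[M]$.
\end{enumerate}
When they hold, $(\cx,\cy,\cz)$ is induced by a homological epimorphism starting in $\ca$.
\end{theorem}
\begin{proof}
$1)\Rightarrow2)$ An $\ch$-projective module in $\iota\cx$ is homotopy equivalent to $\iota P$ for some $\ch$-projective $P\in\cx$. Moreover, $N\otimes\iota P=\iota(N\otimes P)$. So the extended triple is stable under every complex, and Theorem \ref{construction} applies.

$2)\Rightarrow1)$ is the proposition. The last assertion follows from Theorem \ref{construction}.
\end{proof}

\section{Parametrization for derived categories}\label{param}

\subsection{A test category with three objects}\label{three}

For complexes $N$ and $V$, let $\ct=\ct(N,V)$ be the dg category with objects $1,2,3$ and with
\[\ct(i,i)=k,\qquad\ct(1,2)=V,\qquad\ct(2,3)=N,\qquad\ct(1,3)=N\otimes V.\]
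The remaining complexes of morphisms are zero, and the composition $\ct(2,3)\otimes\ct(1,2)\ra\ct(1,3)$ is the identity.

\begin{lemma}
If the TTF triple on $\cd\ct$ with $\cx=\Tria(2^\we)$ is induced by a homological epimorphism starting in $\ct$, then $N\Lt V\ra N\otimes V$ is invertible.
\end{lemma}
\begin{proof}
Let $\ca$ be the full subcategory on $1$ and $2$, and put $P:=\ca(?,2)$. Then $\ct=\ca[N\otimes P]$, and our triple is the extension of the one generated by $P$. By Proposition \ref{onepoint}, we have $N\otimes P\in\Tria(P)$. By \eqref{pN}, the cone of $\bp N\otimes P\ra N\otimes P$ also lies in $\Tria(P)$. This cone is acyclic at the object $2$, so it lies in $\Tria(P)^\bot$ as well. Hence it vanishes in $\cd\ca$. Evaluating at $1$, we find that $\bp N\otimes V\ra N\otimes V$ is a quasi-isomorphism.
\end{proof}

\subsection{A zigzag}\label{zigzag}

Let $N_1,\dots,N_n$ be $k$-modules, with $n\geq2$. Let $\ce=\ce(N_1,\dots,N_n)$ be the $k$-linear category of shape
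\[a_1\xrightarrow{N_1}b_1\xleftarrow{s_1}a_2\xrightarrow{N_2}b_2\xleftarrow{s_2}\cdots\xleftarrow{s_{n-1}}a_n\xrightarrow{N_n}b_n.\]
That is, all the endomorphism rings are $k$, we have $\ce(a_i,b_i)=N_i$, the module $\ce(a_{i+1},b_i)$ is free on $s_i$, and there are no other nonzero morphisms. Let $K_i$ be the cone of $s_i^\we:a_{i+1}^\we\ra b_i^\we$. We consider the compactly generated triple with $\cx=\Tria(K_1,\dots,K_{n-1})$.

\begin{lemma}
If this triple is induced by a homological epimorphism starting in $\ce$, then $N_1\Lt\dots\Lt N_n\ra N_1\otimes\dots\otimes N_n$ is invertible. The same is true if the endomorphism rings of $a_1$ and $b_n$ are replaced by quotients of $k$ over which $N_1$ and $N_n$, respectively, are modules.
\end{lemma}
\begin{proof}
The argument will not involve those two endomorphism rings. Let $F:\ce\ra\cb$ induce the triple. Put $Y:=F_*(Fb_n)^\we$, so that $Y(c)=\cb(Fc,Fb_n)$ and $b_n^\we\ra Y$ is a reflection.

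The module $K_j$ has values $k$ at $b_j$ and $N_j$ at $a_j$, and it is acyclic at every other object. In particular, the objects of $\cx$ are acyclic at $a_n$. Therefore $F:N_n\ra Y(a_n)$ is a quasi-isomorphism.

For $i<n$ and $E\in\cd\ce$, consider the action morphism
\[\mu_i^E:E(b_i)\Lt N_i\ra E(a_i).\]
It is invertible for each $E=K_j$, and so for every $E\in\cx$ by infinite d\'evissage. It is invertible for $E=b_n^\we$, since both sides vanish. Hence $\mu_i^Y$ is invertible.

By Lemma \ref{obstruction}, $F^*K_i$ is contractible. So $F(s_i)$ is invertible in $H^0\cb$. Choose a cycle $t_i\in\cb(Fb_i,Fa_{i+1})$ of degree $0$ representing its inverse. Composition with $t_i$ is a quasi-isomorphism $Y(a_{i+1})\ra Y(b_i)$. Define morphisms of complexes
\begin{align*}
\theta_i:N_n\otimes\dots\otimes N_i&\ra Y(a_i),\\
x_n\otimes\dots\otimes x_i&\mapsto F(x_n)\,t_{n-1}\,F(x_{n-1})\cdots t_i\,F(x_i).
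\end{align*}
By descending induction on $i$, using that $\mu_i^Y$ is invertible, the composition
\[N_n\Lt\dots\Lt N_i\ra N_n\otimes\dots\otimes N_i\xrightarrow{\theta_i}Y(a_i)\]
is invertible in $\cd k$. For $i=1$, this makes the derived tensor product a direct summand of a complex concentrated in degree $0$. So it has no cohomology outside degree $0$.
\end{proof}

\subsection{The optimal hypothesis}\label{optimal}

\begin{theorem}
For a class $\cn$ of complexes of $k$-modules, the following assertions are equivalent:
\begin{enumerate}[1)]
\item $\cn$ is Tor-independent.
\item Let $\ca$ be a dg category whose nonzero complexes of morphisms are words in $\cn$. Then every TTF triple on $\cd\ca$ is induced by a homological epimorphism $\ca\ra\cb$ which is the identity on objects.
\item Let $\ca$ be as in 2), with three objects. Then every compactly generated TTF triple on $\cd\ca$ is induced by some homological epimorphism starting in $\ca$.
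\end{enumerate}
If $\cn$ consists of $k$-modules, they are also equivalent to:
\begin{enumerate}[1)]
\setcounter{enumi}{3}
\item Let $\ca$ be a $k$-linear category with finitely many objects, each of whose modules of morphisms is $0$, $k$ or a member of $\cn$. Then every compactly generated TTF triple on $\cd\ca$ is induced by some homological epimorphism starting in $\ca$.
\end{enumerate}
\end{theorem}
\begin{proof}
$1)\Rightarrow2)$ By Theorem \ref{construction}, it suffices to show that any triple $(\cx,\cy,\cz)$ is stable under any word $W$ in $\cn$. Consider the modules $P$ for which $\bp W\otimes P\ra W\otimes P$ is a quasi-isomorphism. They form a triangulated subcategory of $\ch\ca$ closed under coproducts. By Tor-independence, it contains the modules $A^\we$, and hence all the $\ch$-projective modules. If $P\in\cx$ is $\ch$-projective, we deduce from \eqref{pN} that $W\otimes P\cong\bp W\otimes P$ belongs to $\cx$.

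$2)\Rightarrow3)$ and $2)\Rightarrow4)$ are clear.

$3)\Rightarrow1)$ Apply Lemma \ref{three} to all pairs of words.

$4)\Rightarrow1)$ Apply Lemma \ref{zigzag} to all finite sequences in $\cn$.
\end{proof}

Two homological epimorphisms are \emph{equivalent} if they induce the same triple. Together with subsection \ref{ttf}, the theorem gives the following extension of \cite[Theorem 5]{NS}.

\begin{corollary}
If $\ca$ is Tor-independent, there are bijections between:
\begin{enumerate}[1)]
\item Smashing subcategories of $\cd\ca$.
\item TTF triples on $\cd\ca$.
\item Equivalence classes of recollements of $\cd\ca$.
\item Equivalence classes of homological epimorphisms starting in $\ca$.
\end{enumerate}
\end{corollary}

\subsection{Base rings}\label{base}

\begin{corollary}
The following assertions are equivalent:
\begin{enumerate}[1)]
\item $k$ is von Neumann regular.
\item For every dg category $\ca$ over $k$, every TTF triple on $\cd\ca$ is induced by a homological epimorphism starting in $\ca$.
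\item For every $k$-algebra $\Lambda$ which is finitely generated as a $k$-module, every compactly generated TTF triple on $\cd\Lambda$ is induced by a homological epimorphism of dg categories starting in $\Lambda$.
\end{enumerate}
\end{corollary}
\begin{proof}
Over a von Neumann regular ring, acyclic complexes are pure exact. So every dg category is $k$-flat, and $1)\Rightarrow2)$. The implication $2)\Rightarrow3)$ is clear.

Assume 3) and let $c\in k$. Apply Remark \ref{recognition} and Lemma \ref{zigzag} to the algebra of $\ce(k/ck,k/ck)$. We get $ck/c^2k\cong\Tor_1^k(k/ck,k/ck)=0$. Thus $c\in c^2k$ for every $c$, which is 1).
\end{proof}

\subsection{Examples}\label{examples}

\begin{example}
Let $k=\Z_p[p^{1/p^\infty}]$, where $\Z_p$ is the ring of $p$-adic integers. This is a valuation domain with residue field $\F_p$. Its maximal ideal is flat and idempotent, so $\F_p\Lt\F_p\cong\F_p$. Hence the direct sums of copies of $k$ and $\F_p$ form a Tor-independent class.

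For instance, Corollary \ref{optimal} applies to $\left[\begin{smallmatrix}k&\F_p\\0&k\end{smallmatrix}\right]$. This algebra is not flat over any central subring, since $p$ is a zero divisor in the algebra but not in its centre. So \cite[Theorem 4]{NS} does not cover it, even after changing the base ring.
\end{example}

\begin{example}
Take $k=\Z$ and $N_1=N_2=\F_p$ in subsection \ref{zigzag}, with endomorphism ring $\F_p$ at $a_1$ and at $b_2$. Ordering the objects as $b_1,b_2,a_1,a_2$, we get the ring
\[\Lambda=\begin{bmatrix}\Z&0&\F_p&\Z\\0&\F_p&0&\F_p\\0&0&\F_p&0\\0&0&0&\Z\end{bmatrix}.\]
Since $\Tor_1^\Z(\F_p,\F_p)\neq0$, the triple generated by $K_1$ is not induced by any homomorphism of dg rings starting in $\Lambda$.

The right global dimension of $\Lambda$ is at most $2$. To see it, note that every module is a finite extension of modules concentrated at one object. Those concentrated at $a_1$ are projective, and those at $a_2$ have projective dimension at most $1$. Those at $b_2$ are sums of copies of the quotient of $b_2^\we$ by a module concentrated at $a_2$, so they have projective dimension at most $2$. Those at $b_1$ have a resolution of length $1$ by sums of copies of $b_1^\we/(a_1^\we\oplus a_2^\we)$, so they too have projective dimension at most $2$. Thus the theorem of \cite{BS} on rings of weak global dimension at most $1$ does not extend to dimension $2$, even if dg rings are allowed as targets.

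Replacing $\Z$ by $k=\Z/p^2\Z$, we get a counterexample which is a finite ring with $p^{10}$ elements. Here it does not help to forget the $k$-linear structure, because any dg ring receiving a homomorphism from this ring is a $\Z/p^2\Z$-algebra.
\end{example}

\begin{remark}
For a single triple on a single category, the condition of Theorem \ref{construction} is not necessary. Take $k=\Z$, $V=\F_p$, and $\ca$ and $P$ as in the proof of Lemma \ref{three}. The triple generated by $P$ is not stable under $\F_p$, by that proof. Yet it is induced by the quotient of $\ca$ by the ideal generated by $\id_2$, as Lemma \ref{recognition} shows. We do not know an intrinsic criterion for a single triple which, unlike Theorem \ref{onepoint}, makes no reference to extensions of $\ca$.
\end{remark}

\section{Smashing subcategories for finite dimensional algebras}\label{smash}

\subsection{The conjecture and earlier work}

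In this section $k$ is a field. The \emph{generalized smashing conjecture}, or \emph{telescope conjecture}, for a compactly generated category $\cd$ asserts that every smashing subcategory $\cx$ equals $\Tria(\cx\cap\cd^c)$.

B.~Keller \cite{KellerSmash} disproved it for the derived category of a non-noetherian commutative ring, using Nakayama's lemma and an idempotent ideal inside the Jacobson radical. H.~Krause and J.~\v{S}\v{t}ov\'i\v{c}ek \cite{KSt} proved it for hereditary rings, and observed that Keller's argument gives counterexamples of global dimension $2$. Recently A.~Frolov \cite{Frolov} obtained a smooth category which is not compactly generated, as the kernel of an extension of scalars starting in a skew Laurent polynomial ring. The proof uses an inequality for ranks of matrices. The rings in these examples are not artinian.

For self-injective artin algebras, H.~Krause and \O.~Solberg \cite[Conjecture 7.9]{KS} translated the conjecture for the stable category into a statement on cotorsion pairs, the \emph{telescope conjecture for module categories}. It was studied further in \cite{AST}, and proved for several classes of algebras in \cite{St}. We know of no earlier counterexample over a finite dimensional algebra, either for derived or for stable categories.

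Our construction combines Keller's use of Nakayama's lemma with two older ideas. One is a relation which places an element in the square of the ideal it generates, as in the simple radical ring of E.~S\k{a}siada and P.~M.~Cohn \cite{SC}. The other is the encoding of a finitely presented algebra as a universal localization of a finite dimensional one, due to A.~Neeman, A.~Ranicki and A.~Schofield \cite{NRS}. The use of ranks in subsection \ref{ring} is akin to that in \cite{Frolov}.

\subsection{From a relation to a smashing subcategory}\label{relation}

Let $\ca$ be the $k$-linear category with objects $1,2,3$, generated by the arrows
\[\alpha,\alpha',x:1\ra2,\qquad\beta,\beta',y,z:2\ra3\]
subject to the relations
\begin{equation}\label{rel}
y\alpha=\beta x,\qquad z\alpha=yx,\qquad z\alpha'=\beta'x.
\end{equation}
Let $A$ be its algebra, with idempotents $e_1,e_2,e_3$. It has dimension $3+7+(12-3)=19$. Its global dimension is $2$, since there are relations and there is no path of length $3$. Put $\Sigma:=\{\alpha,\alpha',\beta,\beta'\}$.

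\begin{proposition}
Let $\cd$ be a compactly generated triangulated category and let $\Phi:\ca\ra\cd^c$ be a $k$-linear functor. Let $\cy$ be the class of objects $Y$ such that, for all $n\in\Z$, the map $\cd(\Phi\gamma,Y[n])$ is bijective for $\gamma\in\Sigma$ and zero for $\gamma=x$. Then $\cy$ is the middle class of a TTF triple on $\cd$.
\end{proposition}
\begin{proof}
Let $\cy_0$ be the class defined by the conditions on $\Sigma$ alone. It is the middle class of the triple generated by the cones of the morphisms $\Phi\gamma$, $\gamma\in\Sigma$. So $\cy_0$ is compactly generated, and $\tau^{\cy_0}\Phi$ is a functor $\ca\ra\cy_0^c$ which inverts $\Sigma$. Denoting the arrows and their images by the same letters, we get from \eqref{rel} that
\[x=\beta'^{-1}\beta\;x\;\alpha^{-1}\;x\;\alpha^{-1}\alpha'\]
in $\cy_0^c$. Hence the ideal $\ci$ of $\cy_0^c$ generated by the shifts of $x$ is idempotent, and $\ci[1]=\ci$.

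By adjunction, $\cy$ consists of the objects $Y\in\cy_0$ such that $\cy_0(f,Y)=0$ for all $f\in\ci$. By \ref{ttf}(c), it is the middle class of a TTF triple on $\cy_0$. Thus each of the inclusions $\cy\subseteq\cy_0\subseteq\cd$ has a left and a right adjoint, and so does their composition.
\end{proof}

\subsection{A ring of sequences of matrices}\label{ring}

In $\prod_{n\geq1}M_n(k[[t]])$, the sequences of matrices whose ranks over $k((t))$ are bounded form a two-sided ideal. Let $R$ be the quotient ring.

\begin{lemma}
\begin{enumerate}[1)]
\item There are a nonzero element $\xi\in tR$ and a unit $\sigma\in R$ such that $\sigma\xi=\xi^2\sigma$.
\item Let $L$ be a possibly unbounded complex of finitely generated projective left $R$-modules. If $L/tL$ is acyclic, then so is $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) Put $\xi_n:=\diag(t,t^2,t^4,\dots,t^{2^{n-1}})$. Let $\sigma_n$ be a permutation matrix such that
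\[\sigma_n\xi_n\sigma_n^{-1}=\diag(t^2,t^4,\dots,t^{2^{n-1}},t).\]
This matrix differs from $\xi_n^2$ in a single entry, whereas $\xi_n$ has rank $n$. So we can take for $\xi$ and $\sigma$ the classes of $(\xi_n)$ and $(\sigma_n)$.

2) The element $t$ is central and $1-tr$ is invertible for every $r\in R$. So $tR$ lies in the Jacobson radical. The ring $R/tR$ is a quotient of $\prod_nM_n(k)$, so it is von Neumann regular. Therefore the images of the differentials of $L/tL$, being finitely generated, are direct summands. It follows that $L/tL$ is contractible.

Lift a contraction to a graded endomorphism $h$ of $L$. The morphism of complexes $dh+hd$ is congruent to the identity modulo $t$. By Nakayama's lemma, it is invertible in each degree. As it is also null-homotopic, $L$ is contractible.
\end{proof}

The assignment
\[\alpha,\beta\mapsto1,\qquad\alpha',\beta'\mapsto\sigma,\qquad x,y\mapsto\xi,\qquad z\mapsto\xi^2\]
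respects \eqref{rel}. So there is an $R$-$A$-bimodule $M$ with $Me_i=R$ for $i=1,2,3$, on which each arrow acts as right multiplication by the assigned element. It is free of rank $3$ over $R$. The arrows of $\Sigma$ act bijectively on both $M$ and $M/tM$. The arrow $x$ acts as zero on $M/tM$, but not on $M$.

\subsection{The counterexamples}\label{counter}

Let $A\ltimes A^*$ be the trivial extension of $A$ by its $k$-dual, and put
\[\Lambda:=(A\ltimes A^*)\otimes k[\varepsilon]/(\varepsilon^2).\]
This is a symmetric algebra of dimension $76$ which contains $A$. We regard $A$-modules as $\Lambda$-modules through the projection $\Lambda\ra A$. The stable category $\underline{\operatorname{Mod}}\,\Lambda$ is compactly generated, and its compact objects are those isomorphic to finite dimensional modules \cite[subsection 1.5]{Krause}.

\begin{theorem}
Each of the categories $\cd A$ and $\underline{\operatorname{Mod}}\,\Lambda$ has a smashing subcategory which is not generated by compact objects.
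\end{theorem}
\begin{proof}
Let $(\Gamma,\cd)$ be either $(A,\cd A)$ or $(\Lambda,\underline{\operatorname{Mod}}\,\Lambda)$. For every compact object $P$ there is a complex $C_P$ of finitely generated projective $\Gamma$-modules such that
\[\cd(P,E[n])\cong H^n\Hom_\Gamma(C_P,E)\]
for all $\Gamma$-modules $E$ and all $n\in\Z$. In the first case $C_P$ is a bounded complex isomorphic to $P$. In the second it is a complete projective resolution of a finite dimensional module isomorphic to $P$.

\emph{First step: the triple.} Define $\Phi:\ca\ra\cd^c$ by $\Phi(i):=e_iA$ in the first case and by $\Phi(i):=e_i\Lambda/e_i\Lambda\varepsilon$ in the second. The arrows act by left multiplication. Let $(\cx,\cy,\cz)$ be the triple given by Proposition \ref{relation}.

Let $E$ be an $A$-module. In the first case, $\cd(\Phi(i),E[n])$ is $Ee_i$ for $n=0$ and is zero otherwise. In the second case, $\Phi(i)$ has the complete resolution
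\[\cdots\xrightarrow{\varepsilon}e_i\Lambda\xrightarrow{\varepsilon}e_i\Lambda\xrightarrow{\varepsilon}\cdots,\]
which is functorial in $i$. Since $E\varepsilon=0$, we get $\cd(\Phi(i),E[n])\cong Ee_i$ for all $n$, naturally in $i$. In both cases, $E\in\cy$ if and only if the arrows of $\Sigma$ act bijectively on $E$ and $x$ acts as zero. Hence
\[M/tM\in\cy\qquad\text{and}\qquad M\notin\cy.\]

\emph{Second step: the compact objects of $\cx$ do not detect $M$.} Let $P\in\cx\cap\cd^c$. Then $L:=\Hom_\Gamma(C_P,M)$ is a complex of finitely generated projective left $R$-modules, and
\[L/tL\cong\Hom_\Gamma(C_P,M/tM).\]
This complex is acyclic because $P\in\cx$ and $M/tM\in\cy$. By Lemma \ref{ring}, so is $L$. In other words, $\cd(P,M[n])=0$ for all $n$.

Thus $M$ is right orthogonal to $\Tria(\cx\cap\cd^c)$, but not to $\cx$. So the two subcategories differ.
\end{proof}

By \cite{KSt}, the global dimension of $A$ is the smallest possible.

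A cotorsion pair is \emph{of finite type} if its right-hand class is $\ker\Ext^1(\cs,?)$ for a set $\cs$ of finitely generated modules. For a complete hereditary cotorsion pair over an artin algebra with both classes closed under direct limits, the conjecture of Krause and Solberg is equivalent to the assertion that the pair is of finite type \cite{AST}.

\begin{corollary}
There is a complete hereditary cotorsion pair in $\operatorname{Mod}\Lambda$ which is not of finite type, although both of its classes are closed under direct limits.
\end{corollary}
\begin{proof}
Regard the classes $\cx$ and $\cy$ above as classes of $\Lambda$-modules. For $n\geq1$, the group $\Ext^n_\Lambda(X,Y)$ is the group of stable morphisms $X\ra Y[n]$. So $(\cx,\cy)$ is a hereditary cotorsion pair. It is complete because the truncation triangles can be realized by short exact sequences. If $\cy=\ker\Ext^1_\Lambda(\cs,?)$ for a set $\cs$ of finite dimensional modules, then $\cs\subseteq\cx\cap\cd^c$. The second step above would give $M\in\cy$, a contradiction.

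The class $\cy$ is closed under direct limits, since the functors $\cd(\Phi(i),?[n])$ commute with them. For $\cx$ we use a standard argument. It suffices to treat a continuous well-ordered system $(X_\mu)_{\mu<\lambda}$ of modules of $\cx$. The kernels of the maps
\[\bigoplus_{\mu<\nu}X_\mu\ra\varinjlim_{\mu<\nu}X_\mu,\qquad\nu\leq\lambda,\]
form a continuous chain whose nonzero factors are modules of the system. By Eklof's lemma \cite{GT}, the last kernel lies in $\cx$. Since $\cx$ is closed under coproducts and under cokernels of monomorphisms, it contains $\varinjlim X_\mu$.
\end{proof}

\begin{remark}
Unlike the subcategory in Keller's example, ours contain nonzero compact objects, such as the cone of $\Phi\alpha$. We do not know whether the derived category of a finite dimensional algebra can have a nonzero smashing subcategory containing none.
\end{remark}

\end{document}
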